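\documentclass[10pt]{amsart}

\usepackage{amsmath, amscd, amssymb}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\dual{^{\vee}}
\def\lra{\longrightarrow}
\def\sub{\subset}
\def\tB{\tilde B}
\def\Bo{B^{\circ}}
\def\sh{\pi^{\sharp}}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\image}{Im}
\DeclareMathOperator{\divg}{div}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}

\title{Degeneracy loci of Poisson structures on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

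\begin{document}

\begin{abstract}
We show that a Poisson structure of generic rank $2r\ge 4$ on a Fano
manifold has rank at most $2r-4$ along a subvariety of dimension at
least $2r-3$. This settles Bondal's conjecture for the second
degeneracy locus in every dimension and corank, and the whole
conjecture for Poisson structures of rank at most four. The main
tool is a local statement: on a smooth complex variety, a
skew-symmetric matrix of generic corank $c$ can drop rank only in
codimension at most $c+2$.
\end{abstract}
\maketitle

\section{Introduction}

A holomorphic Poisson structure $\pi$ on a complex manifold $X$ of
dimension $n$ divides $X$ into symplectic leaves. The first
invariants of this decomposition are the degeneracy loci
\[
D_{2k}=\{x\in X\mid \rank \pi_x\le 2k\}.
\]
For a bivector field subject to no condition, the expected
codimension of $D_{2k}$ is $\binom{n-2k}{2}$, so that most of these
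loci should be empty. The Jacobi identity makes them much larger. In
1993, Bondal \cite{Bondal} made the following prediction; see also
\cite{Beauville}.

\begin{conj}\label{bondal}
Let $\pi$ be a Poisson structure on a connected Fano manifold $X$,
and let $0\le 2k<\dim X$. Then $D_{2k}$ has an irreducible component
of dimension at least $2k+1$.
\end{conj}

Let $2r$ be the generic rank of $\pi$. For $k\ge r$ there is nothing
to prove. The first degeneracy locus $D_{2r-2}$ is governed by
Bott's vanishing theorem, as was discovered by Polishchuk
\cite{Polishchuk}. The second one, $D_{2r-4}$, is harder. Gualtieri
and Pym \cite{GP} proved the conjectured bound for it when $\pi$ is
generically symplectic, which gave the conjecture in dimension four.
Recently Druel, Pereira, Pym and Touzet \cite{DPPT2} proved the
conjecture in dimension five, and obtained results on $D_{2r-4}$ in
the case $n=2r+1$. In another direction, Aza \cite{Aza} showed that
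of two consecutive distinct degeneracy loci at least one has the
predicted dimension. For a general Fano manifold, even the
non-emptiness of $D_{2r-4}$ does not follow from these results;
compare \cite[\S 6.3]{DPPT1}.

In this paper, we prove the conjecture for the second degeneracy
locus with no assumption on the dimension, on the corank $n-2r$, or
on the singularities of $\pi$.

\begin{theo}\label{main}
Let $\pi$ be a Poisson structure of generic rank $2r$ on a connected
Fano manifold. Then Conjecture \ref{bondal} holds for all $k\ge
r-2$. In particular, when $r\ge 2$ the locus $D_{2r-4}$ has an
irreducible component of dimension at least $2r-3$.
\end{theo}

\begin{coro}
Conjecture \ref{bondal} holds in every dimension for Poisson
structures of generic rank at most four.
\end{coro}

We do not prove the conjecture for $k\le r-3$. For those loci we
only show that they are non-empty.

The proof combines a local and a global ingredient, and the paper is
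arranged accordingly. Section 2 contains the local one, which makes
no reference to Poisson geometry.

\begin{theo}\label{pfaff}
Let $A$ be a skew-symmetric $N\times N$ matrix of regular functions
on a smooth connected complex variety. Let $2r$ be its generic rank
and let $c=N-2r$. Then every irreducible component of the locus
$\{\rank A<2r\}$ has codimension at most $c+2$.
\end{theo}

For $c\le 1$ this is classical. The general bound of Bruns
\cite{Bruns} for ideals of minors gives codimension at most $2c+1$,
which cannot be improved on singular varieties (see section 5).
Height bounds for ideals of minors that exploit the regularity of
the base are found in \cite{EHU}. To prove Theorem \ref{pfaff} we
show that the inverse of $A$ modulo its kernel cannot have a pole in
higher codimension. The argument is a local form of the method by
which Le Potier \cite{LePotier} and Peternell, Le Potier and
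Schneider \cite{PLS} derive vanishing theorems for a vector bundle
from the Akizuki--Nakano theorem on its projectivization.

Theorem \ref{pfaff} says nothing when the rank never drops. In
section 3 we exclude this possibility by means of Mori theory.

\begin{prop}\label{zero}
Let $X$ be a connected projective manifold such that
$H^{2k}(X,\cO_X)=0$ for all $k>0$. Then every Poisson structure on
$X$ has a zero.
\end{prop}

In section 4, we apply Theorem \ref{pfaff} to the matrix of $\pi$
bordered by the modular vector field, and deduce Theorem \ref{main}.
This matrix describes the Poisson structure induced on the total
space of the canonical bundle, which was studied in
\cite{Polishchuk, GP}. In section 5, we explain what prevents the
method from reaching the lower degeneracy loci.

All varieties are defined over $\CC$. For a vector space or a vector
bundle $V$, we write $\PP(V)$ for the space of lines in $V$.

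\section{Degeneracy loci of skew-symmetric matrices}

A skew form of constant rank has an inverse on the quotient by its
kernel. The purpose of this section is to show that such an inverse
extends across subsets of large codimension, and to deduce Theorem
\ref{pfaff}.

We fix the following notation. Let $B$ be a smooth connected affine
variety of dimension $d\ge 2$ whose cotangent bundle is trivial; let
$o\in B$ be a point and let $\Bo=B-\{o\}$. Let $V$ be a finite
dimensional vector space, and suppose given a subbundle of
$V\otimes\cO_{\Bo}$ of rank $c\ge 1$. Resolving the associated
rational map to the Grassmannian, we obtain a projective birational
morphism $\rho:\tB\to B$ such that
\begin{itemize}
\item $\tB$ is smooth and $\rho$ is an isomorphism over $\Bo$;
\item $E=\rho^{-1}(o)_{\mathrm{red}}$ is a simple normal crossing divisor;
\item the given subbundle extends to a subbundle $K\sub V\otimes\cO_{\tB}$.
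\end{itemize}
We let $Q=(V\otimes\cO_{\tB})/K$, and we identify $\Bo$ with
$\tB-E$. Our goal is

\begin{lemm}[Extension Lemma]\label{ext}
Suppose $d\ge c+3$. Then every section of $\wedge^2Q$ over $\Bo$
extends to $\tB$.
\end{lemm}

\subsection{Vanishing of local cohomology}

We shall use Steenbrink's vanishing theorem \cite[Theorem
2]{Steenbrink}. Let $M$ be an irreducible projective variety of
dimension $m$, let $\cL$ be an ample line bundle on $M$, and let
$\Sigma\sub M$ be a proper closed subset containing the singular
locus. Let $\nu:\tilde M\to M$ be a resolution that is an
isomorphism over $M-\Sigma$, and suppose $\bar
D=\nu^{-1}(\Sigma)_{\mathrm{red}}$ is a simple normal crossing
divisor. The theorem says that
\begin{equation}\label{steen}
H^b\bigl(\tilde M,\Omega^a_{\tilde M}(\log \bar D)(-\bar D)
\otimes\nu^*\cL\bigr)=0\quad\text{for } a+b>m.
\end{equation}

We apply it to the projective bundle
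\[
p:P=\PP(K)\lra \tB,\qquad D=p^{-1}(E),\qquad m=\dim P=d+c-1.
\]
Here $P\sub\tB\times\PP(V)$, and the tautological bundle
$\cO(-1)\sub p^*K$ is pulled back from $\PP(V)$.

\begin{lemm}\label{nakano}
For $j>0$ and $a+b<m$, we have
$H^b_D\bigl(P,\Omega^a_P(\log D)\otimes\cO(-j)\bigr)=0$.
\end{lemm}

\begin{proof}
We pick a projective compactification $\bar B$ of $B$ and an ample
line bundle $\cA$ on it. We let $M\sub\bar B\times\PP(V)$ be the
closure of $\PP(K|_{\Bo})$, and let $\Sigma$ be the part of $M$
lying over $\bar B-\Bo$. The variety $P$ is a resolution of the part
of $M$ lying over $B$. It extends to a resolution $\nu:\tilde M\to
M$ of the kind required above, with $\bar D\cap P=D$. Let $f:\tilde
M\to\bar B$ be the projection and let
\[
\cW=\Omega^{m-a}_{\tilde M}(\log \bar D)(-\bar D)\otimes\cO(j).
\]
The line bundle $\cA^l\boxtimes\cO(j)$ is ample on $M$ for $l>0$,
and $(m-a)+(m-b)>m$. Hence for large $l$, Serre vanishing and
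\eqref{steen} give
\[
H^0(\bar B,R^{m-b}f_*\cW\otimes\cA^l)
=H^{m-b}(\tilde M,\cW\otimes f^*\cA^l)=0 .
\]
Thus $R^{m-b}f_*\cW=0$.

Since $D$ is the support of the fiber $f^{-1}(o)$, the theorem on
formal functions shows that $H^{m-b}$ of the completion of $\cW$
along $D$ vanishes. By formal duality \cite[III, Theorem
3.3]{Hartshorne}, this group is the dual of $H^b_D(\tilde
M,\cW\dual\otimes\omega_{\tilde M})$. The lemma follows because
$\cW\dual\otimes\omega_{\tilde M}$ restricts to $\Omega^a_P(\log
D)\otimes\cO(-j)$ on $P$.
\end{proof}

Pushing forward to $\tB$, we obtain three vanishing statements.

\begin{lemm}\label{three}
The following hold.
\begin{enumerate}
\item $H^i_E(\tB,K)=0$ for $i\le d-c$.
\item $H^i_E(\tB,\wedge^2K)=0$ for $i\le d-c+1$.
\item There is an exact sequence of vector bundles
\begin{equation}\label{seqE}
0\lra\Omega^1_{\tB}(\log E)\otimes\wedge^2K\lra\cE\lra S^2K\lra0
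\end{equation}
such that $H^i_E(\tB,\cE)=0$ for $i\le d-c$.
\end{enumerate}
\end{lemm}

\begin{proof}
The fibers of $p$ are projective spaces of dimension $c-1$. For
$j>0$, Bott's formula shows that $R^ip_*\Omega^t_{P/\tB}(-j)=0$
unless $i=c-1$. By relative duality, $R^{c-1}p_*\Omega^t_{P/\tB}(-j)$
is the dual of $p_*\Omega^{c-1-t}_{P/\tB}(j)$. We have
\[
p_*\cO(1)=K\dual,\qquad p_*\cO(2)=S^2K\dual,\qquad
p_*\Omega^1_{P/\tB}(2)=\wedge^2K\dual,
\]
while $p_*\Omega^s_{P/\tB}(j)=0$ for $s\ge j$.

The bundle $\Omega^a_P(\log D)$ has a decreasing filtration with
graded pieces
\[
p^*\Omega^s_{\tB}(\log E)\otimes\Omega^{a-s}_{P/\tB},\qquad s\ge 0,
\]
of which the piece $s=0$ is a quotient. Therefore the only non-zero
direct image of $\Omega^a_P(\log D)\otimes\cO(-j)$ is
\[
\cE_{a,j}=R^{c-1}p_*\bigl(\Omega^a_P(\log D)\otimes\cO(-j)\bigr),
\]
and it is filtered by the direct images of the graded pieces. By the
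formulas above,
\[
\cE_{c-1,1}=K,\qquad \cE_{c-2,2}=\wedge^2K,
\]
and $\cE=\cE_{c-1,2}$ is an extension of the form \eqref{seqE}. (For
$c=1$, both sides of the second identity are zero.) The Leray
spectral sequence gives
\[
H^i_E(\tB,\cE_{a,j})=H^{i+c-1}_D\bigl(P,\Omega^a_P(\log
D)\otimes\cO(-j)\bigr).
\]
By Lemma \ref{nakano}, this vanishes when $a+i<d$. Taking $a=c-1$
and $a=c-2$ proves the lemma.
\end{proof}

\subsection{Proof of the Extension Lemma}

For a sheaf $\cW$ on $\tB$, we denote by
\[
\partial:H^i(\Bo,\cW)\lra H^{i+1}_E(\tB,\cW)
\]
the boundary map. Its kernel consists of the classes that extend to
$\tB$. It is functorial in $\cW$, and commutes up to sign with the
connecting homomorphisms of short exact sequences. The next lemma is
where the smoothness of $B$ is essential.

\begin{lemm}\label{sym}
Suppose $d\ge c+3$. Then $\partial:H^2(\Bo,S^2K)\to
H^3_E(\tB,S^2K)$ is zero.
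\end{lemm}

\begin{proof}
The connecting homomorphisms of \eqref{seqE} give a diagram
\[
\begin{CD}
H^2(\Bo,S^2K) @>>> H^3(\Bo,\Omega^1_{\Bo}\otimes\wedge^2K)\\
@V{\partial}VV @VV{\partial}V\\
H^3_E(\tB,S^2K) @>>> H^4_E\bigl(\tB,\Omega^1_{\tB}(\log
E)\otimes\wedge^2K\bigr)
\end{CD}
\]
that commutes up to sign. The bottom arrow is injective, because
$H^3_E(\tB,\cE)=0$ by Lemma \ref{three}(3). So it is enough to show
that the right vertical arrow is zero.

The homomorphism $\rho^*\Omega^1_B\to\Omega^1_{\tB}(\log E)$ is an
isomorphism over $\Bo$. By functoriality, the right vertical arrow
factors through
\[
H^4_E(\tB,\rho^*\Omega^1_B\otimes\wedge^2K)\cong
H^4_E(\tB,\wedge^2K)^{\oplus d}.
\]
This group vanishes by Lemma \ref{three}(2), since $4\le d-c+1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ext}]
Let $\cM$ be the kernel of $\wedge^2V\otimes\cO_{\tB}\to\wedge^2Q$.
We have exact sequences
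\[
0\to\cM\to\wedge^2V\otimes\cO_{\tB}\to\wedge^2Q\to0,\qquad 0\to
S^2K\to K\otimes V\to\cM\to0,
\]
as one sees by splitting $V\otimes\cO_{\tB}=K\oplus Q$ locally. We
write $\delta$ for the composite of their connecting homomorphisms,
either over $\Bo$ or with supports in $E$.

Regular functions on $\Bo$ extend to $B$, and $H^1(\tB,\cO_{\tB})=0$
because $B$ is smooth and affine. Hence $H^1_E(\tB,\cO_{\tB})=0$.
Also $H^2_E(\tB,K\otimes V)=0$ by Lemma \ref{three}(1). Consequently
both arrows in
\begin{equation}\label{inj}
\delta:H^1_E(\tB,\wedge^2Q)\lra H^2_E(\tB,\cM)\lra H^3_E(\tB,S^2K)
\end{equation}
are injective.

Now let $\omega\in H^0(\Bo,\wedge^2Q)$. Then $\delta\omega\in
H^2(\Bo,S^2K)$, and Lemma \ref{sym} gives
$\delta\partial\omega=\pm\partial\delta\omega=0$. By the injectivity
of \eqref{inj}, $\partial\omega=0$. Thus $\omega$ extends to $\tB$.
\end{proof}

\subsection{Proof of Theorem \ref{pfaff}}

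When $c=0$, the locus is the zero set of the Pfaffian and the
assertion is clear. We assume $c\ge1$, and suppose that the locus
has a component of codimension $d\ge c+3$. Cutting transversally at
a general point $o$ of this component, we find a smooth connected
affine variety $B$ of dimension $d$ through $o$ such that $A$ has
rank $2r$ on $\Bo$ and smaller rank at $o$. We shall shrink $B$
around $o$ as needed; in particular we may take $\Omega^1_B$ to be
trivial.

We regard $A$ as a skew form on $\cO_B^N$. A complement of $\ker
A(o)$ in $\CC^N$ spans a subbundle on which $A$ is non-degenerate.
Its orthogonal complement is a subbundle, which we may write as
$V\otimes\cO_B$. The restriction of $A$ to it is a form
\[
\alpha:\wedge^2V\otimes\cO_B\lra\cO_B
\]
that vanishes at $o$. Over $\Bo$, it has corank $c$ and positive
rank.

We form $\tB$, $K$ and $Q$ using the kernel of $\alpha$ over $\Bo$.
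The pullback of $\alpha$ annihilates $K\otimes V$ over $\Bo$, hence
everywhere. It therefore descends to
\[
\bar\alpha:\wedge^2Q\lra\cO_{\tB},
\]
and $\bar\alpha$ vanishes along $E$ since $\alpha(o)=0$. Over $\Bo$,
the form $\bar\alpha$ is non-degenerate and $Q\ne0$. A constant
multiple of its inverse is thus a section $\omega\in
H^0(\Bo,\wedge^2Q)$ with $\bar\alpha(\omega)=1$. By the Extension
Lemma, $\omega$ extends to $\tB$. Then $\bar\alpha(\omega)=1$ holds
along $E$ as well, which is a contradiction. \qed

\section{Existence of zeros}

We now turn to Proposition \ref{zero}. By a \emph{regular foliation}
on a manifold $Y$ we mean an involutive subbundle $\cF\sub T_Y$. We
call it \emph{minimal} if the only Zariski closed subsets of $Y$
that are unions of leaves are $\emptyset$ and $Y$. A Poisson
structure without zeros produces a minimal foliation with trivial
determinant, so the essential point is

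\begin{prop}\label{form}
Let $Y$ be a connected projective manifold and let $\cF$ be a
minimal regular foliation on $Y$ of rank $s>0$. Suppose $\det\cF$ is
generated by a global section $v\in H^0(Y,\wedge^sT_Y)$. Then there
is a form $\sigma\in H^0(Y,\Omega^s_Y)$ with $\sigma(v)=1$.
\end{prop}

We shall prove this by induction on $\dim Y$, using an extremal
contraction. Deformation of maps along a foliation, which we use to
control the contraction, goes back to Miyaoka \cite{Miyaoka}. For
earlier work on foliations with trivial determinant, see \cite{LPT,
Druel, DPPT1}.

\subsection{Partial connections}

Let $U$ be a smooth variety, let $\cF\sub T_U$ be a subbundle and
let $N\dual\sub\Omega^1_U$ be its annihilator. A \emph{partial
connection} along $\cF$ on a line bundle $L$ is a $\CC$-linear map
$L\to L\otimes\cF\dual$ satisfying the Leibniz rule. We need Bott's
vanishing theorem \cite{Bott} in the following form.

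\begin{lemm}\label{bott}
Suppose $L$ has a partial connection along $\cF$. Let $g:W\to U$ be
a morphism from a connected projective manifold of dimension $e$
such that $\int_Wc_1(g^*L)^e\ne0$. Then $g^*N\dual\to\Omega^1_W$ is
generically surjective.
\end{lemm}

\begin{proof}
The image of the Atiyah class of $L$ under $H^1(U,\Omega^1_U)\to
H^1(U,\cF\dual)$ is the obstruction to a partial connection. Hence
the Atiyah class comes from $H^1(U,N\dual)$, and $c_1(g^*L)^e$ lies
in the image of
\[
H^e(W,\wedge^eg^*N\dual)\lra H^e(W,\Omega^e_W).
\]
So the homomorphism $\wedge^eg^*N\dual\to\Omega^e_W$ is not zero.
\end{proof}

\subsection{Extremal contractions}

In this subsection, $Y$, $\cF$ and $v$ are as in Proposition
\ref{form}, and we suppose that $K_Y$ is not nef. By the cone and
contraction theorems \cite{KM}, there is an extremal ray spanned by
a rational curve $C$ with $0<-K_Y\cdot C\le\dim Y+1$, and there is a
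surjective morphism with connected fibers
\[
\phi:Y\lra Y'
\]
to a normal projective variety that contracts exactly the curves of
this ray. The bundle $K_Y^{-1}$ is ample on the fibers of $\phi$.

\begin{lemm}\label{transv}
Let $F$ be an irreducible closed subvariety of a fiber of $\phi$.
Then $T_xF\cap\cF_x=0$ for general $x\in F$. Furthermore, every
holomorphic arc that is tangent to $\cF$ and is contracted by $\phi$
is constant.
\end{lemm}

\begin{proof}
Since $\det\cF$ is trivial, $K_Y\cong\det N\dual$. As $\cF$ is
involutive, the Lie derivative defines a partial connection along
$\cF$ on $N\dual$, hence on $K_Y$. Lemma \ref{bott}, applied to a
resolution of $F$, gives the first assertion.

For the second, suppose the arc is not constant and let $F$ be its
Zariski closure. The points $x\in F$ at which $F$ is singular or
$T_xF\cap\cF_x\ne0$ form a proper closed subset of $F$. This subset
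contains the arc, which is impossible.
\end{proof}

\begin{lemm}\label{fibertype}
We have $\dim Y'<\dim Y$.
\end{lemm}

\begin{proof}
Let $\Sigma\sub Y$ be the union of the rational curves $C$ that are
contracted by $\phi$ and satisfy $-K_Y\cdot C\le \dim Y+1$. These
curves have bounded degree, and every component of a limit of such
curves is again such a curve. Thus $\Sigma$ is a non-empty Zariski
closed subset. We shall show that it is a union of leaves. Then
$\Sigma=Y$ by minimality, and the lemma follows.

Let $x\in\Sigma$, and let $f:\PP^1\to Y$ be the normalization of one
of these curves, with $f(0)=x$. For a local submersion $\tau$
defining $\cF$, we consider the equation $\tau(y)=\tau(f(t))$ in
$(t,y)\in\PP^1\times Y$. Near the graph of $f$, its solution set
does not depend on $\tau$. We obtain a complex submanifold $\Gamma$
of dimension $s+1$ in a neighborhood of the graph. The normal bundle
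of the graph in $\Gamma$ is $f^*\cF$, which has degree zero. Let
$\cB$ be the germ of the Douady space of $\Gamma$ at the graph. The
standard estimate of deformation theory gives
\[
\dim\cB\ge h^0(f^*\cF)-h^1(f^*\cF)=s.
\]
The points $b\in\cB$ are graphs of maps $f_b:\PP^1\to Y$ such that
$f_b(t)$ lies on the local leaf through $f(t)$ for every $t$. These
maps have the same homology class as $f$. Hence they are contracted
by $\phi$, and their images lie in $\Sigma$.

Let $\Lambda$ be the germ of the leaf at $x$. We claim that
\[
\mathrm{ev}:\cB\lra\Lambda,\qquad b\longmapsto f_b(0),
\]
is finite. Otherwise there is a non-constant arc $b(z)$ in
$\mathrm{ev}^{-1}(x)$. For each $t$, the arc $z\mapsto f_{b(z)}(t)$
lies both in a leaf and in $\phi^{-1}(\phi(x))$. By Lemma
\ref{transv} it is constant. So $b(z)$ is constant, and the claim is
proved.

Since $\dim\cB\ge s=\dim\Lambda$, the finite map $\mathrm{ev}$ is
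surjective. Therefore $\Lambda\sub\Sigma$. As $\Sigma$ is closed and
$x$ is arbitrary, $\Sigma$ is a union of leaves.
\end{proof}

We let $\cR\sub T_Y$ be the sheaf of vector fields that annihilate
$\phi^{-1}\cO_{Y'}$. It is involutive and saturated, hence
reflexive.

\begin{lemm}\label{regular}
The sheaf $\cR$ is a subbundle of $T_Y$, and $\cR_x\cap\cF_x=0$ for
all $x\in Y$.
\end{lemm}

\begin{proof}
Let $Y'_0\sub Y'$ be a smooth dense open subset over which $\phi$ is
smooth, and let $Y_0=\phi^{-1}(Y'_0)$. For $y\in Y'_0$, the map
$x\mapsto d\phi(v_x)\in\wedge^sT_yY'$ is constant on the compact
connected fiber over $y$. It is non-zero by Lemma \ref{transv}.
Hence, over $Y_0$, the differential $d\phi$ maps $\cF$
isomorphically onto the pullback of a subbundle $\cF'\sub T_{Y_0'}$.
Local sections of $\cF'$ lift to sections of $\cF$, so $\cF'$ is
involutive. It follows that
$\cF\oplus\cR=(d\phi)^{-1}(\phi^*\cF')$ is an involutive subbundle
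over $Y_0$.

Let $\cH\sub T_Y$ be the saturation of $\cF+\cR$. It is involutive
and contains $\cF$, so it is preserved by the flows of local
sections of $\cF$. The locus where $\cH$ is not a subbundle is
therefore a union of leaves of $\cF$. By minimality it is empty.

It remains to show that
\begin{equation}\label{iso}
\cR\lra\cH/\cF
\end{equation}
is an isomorphism, for then $\cH=\cF\oplus\cR$. We know this over
$Y_0$. Because both sheaves are reflexive, it suffices to check it
at a general point $x$ of a prime divisor $\Delta\sub Y-Y_0$.

Let $w$ be a local equation of $\Delta$. Since $\Delta$ does not
dominate $Y'$, there is a non-zero local function $h$ on $Y'$ that
vanishes on $\phi(\Delta)$. Near $x$ we have $\phi^*h=uw^l$, with
$u$ a unit and $l>0$. A vector field annihilating $uw^l$ is tangent
to $\Delta$. Hence $\cR$, which is a subbundle near $x$, satisfies
\[
\cR_x\sub\ker d(\phi|_\Delta)_x .
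\]
On a dense open subset of $\Delta$, these kernels form a vector
bundle and are the tangent spaces to the fibers of $\phi|_\Delta$.
The condition that they meet $\cF$ trivially is open, and by Lemma
\ref{transv} it holds somewhere. So $\cR_x\cap\cF_x=0$ for general
$x\in\Delta$. As the two sides of \eqref{iso} have equal rank,
\eqref{iso} is an isomorphism at $x$.
\end{proof}

\subsection{Holomorphic forms and zeros}

We need two published results. The first is due to Loray, Pereira
and Touzet \cite[\S5]{LPT}: if $Y$ is a projective manifold with
$K_Y$ pseudo-effective and $\cF$ is a foliation on $Y$ with
$c_1(\cF)=0$, then $\cF$ is a direct summand of $T_Y$. The second is
due to H\"oring \cite[Corollary 2.11]{Horing}: a regular foliation
on a compact K\"ahler manifold that has a compact rationally
connected leaf is the relative tangent bundle of a submersion onto a
compact manifold.

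\begin{proof}[Proof of Proposition \ref{form}]
If $K_Y$ is nef, the first result gives a projection $T_Y\to\cF$.
Its $s$-th exterior power $\wedge^sT_Y\to\det\cF=\cO_Y\cdot v$ is
the required form.

Suppose $K_Y$ is not nef. By Lemmas \ref{fibertype} and
\ref{regular}, $\cR$ is a regular foliation of positive rank. A
general fiber of $\phi$ is a leaf of $\cR$. It is a Fano manifold,
hence is rationally connected \cite[V.2]{Kollar}. By the second
result, $\cR=\ker d\psi$ for a submersion $\psi:Y\to Y_1$, which we
may take to have connected fibers. The manifold $Y_1$ is projective,
because the family of fibers of $\psi$ maps it injectively to the
Hilbert scheme of $Y$.

As in the proof of Lemma \ref{regular}, $d\psi(v)$ is constant on
the fibers of $\psi$. It defines a section $v_1\in
H^0(Y_1,\wedge^sT_{Y_1})$, which vanishes nowhere since
$\cR_x\cap\cF_x=0$ for all $x$. Thus $v_1$ generates the determinant
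of a regular foliation $\cF_1$ on $Y_1$, and $\psi$ maps leaves of
$\cF$ into leaves of $\cF_1$. The preimage of a union of leaves of
$\cF_1$ is a union of leaves of $\cF$, so $\cF_1$ is minimal. Since
$\dim Y_1<\dim Y$, by induction there is an $s$-form $\sigma_1$ on
$Y_1$ with $\sigma_1(v_1)=1$. We take $\sigma=\psi^*\sigma_1$.
\end{proof}

For a Poisson structure $\pi$, we define $\sh:\Omega^1_X\to T_X$ by
$\eta(\sh\xi)=\pi(\xi,\eta)$. We say that a subset of $X$ is
\emph{invariant} if it is preserved by the local flows of the
Hamiltonian vector fields $\sh(df)$. The loci $D_{2k}$ are
invariant. So are the irreducible components and the singular locus
of an invariant subvariety.

\begin{proof}[Proof of Proposition \ref{zero}]
Suppose $\pi$ has no zero. We choose a minimal non-empty invariant
closed subvariety $Y\sub X$. By the preceding remarks, $Y$ is smooth
and connected, and $\pi$ has constant rank $2k>0$ along $Y$. The
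image of $\sh|_Y$ is then a minimal regular foliation on $Y$, whose
determinant is generated by $v=\pi^k|_Y$. Proposition \ref{form}
gives a form $\sigma\in H^0(Y,\Omega^{2k}_Y)$ with $\sigma(v)=1$.

Let $\Theta$ be a K\"ahler form on $X$. The contraction
$\gamma=\iota_{\pi^k}(\Theta^{2k})$ is a $\bar\partial$-closed
$(0,2k)$-form on $X$. Since $\pi$ is tangent to $Y$, its restriction
to $Y$ is $\iota_v(\Theta|_Y^{2k})$. Let $e=\dim Y$. A computation
in an orthonormal frame shows that on $Y$,
\[
\sigma\wedge\gamma\wedge\Theta^{e-2k}=\kappa\,\sigma(v)\,\Theta^{e}
=\kappa\,\Theta^e,
\]
where $\kappa\ne0$ depends only on $e$ and $k$. The integral of this
form over $Y$ is non-zero, so $\gamma$ is not $\bar\partial$-exact.
This contradicts $H^{2k}(X,\cO_X)=0$.
\end{proof}

\section{The first two degeneracy loci}

From now on, $X$ is a connected Fano manifold of dimension $n$ and
$\pi$ is a Poisson structure on $X$ of generic rank $2r>0$.

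\subsection{The modular vector field}

Let $\mu$ be a local volume form on $X$. The \emph{modular vector
field} $Z_\mu$ of \cite{Polishchuk, Weinstein} is the derivation
\[
Z_\mu(f)=\divg_\mu\bigl(\sh(df)\bigr).
\]
For a unit $u$, one has
\begin{equation}\label{change}
Z_{u\mu}=Z_\mu-\sh(du/u).
\end{equation}

\begin{defi}
A point $x\in X$ is \emph{tangential} if $Z_\mu(x)\in\image\sh_x$.
\end{defi}

By \eqref{change}, this does not depend on the choice of $\mu$,
algebraic or analytic. Hence the set of tangential points is
preserved by local Poisson automorphisms, and so is invariant. Near
a point of rank $2r$ the rank is constant, and there are Darboux
coordinates in which $\pi$ has constant coefficients. For the
coordinate volume form we then have $Z_\mu=0$. Thus every point of
rank $2r$ is tangential.

On a Zariski open set where $\Omega^1_X$ is trivial, we choose $\mu$
and consider the skew form
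\begin{equation}\label{border}
A_\mu\bigl((\xi,a),(\eta,b)\bigr)=\pi(\xi,\eta)+b\,\xi(Z_\mu)-a\,\eta(Z_\mu)
\end{equation}
on $\Omega^1_X\oplus\cO_X$. Its kernel at a point consists of the
pairs $(\xi,a)$ with $\sh\xi=aZ_\mu$ and $\xi(Z_\mu)=0$. Since
$\image\sh_x$ is the annihilator of $\ker\sh_x$, we obtain
\begin{equation}\label{rank}
\rank A_\mu(x)=\begin{cases}\rank\pi_x&\text{if $x$ is tangential,}\\
\rank\pi_x+2&\text{otherwise.}\end{cases}
\end{equation}
In particular this rank does not depend on $\mu$, and the sets
\[
T_{2k}=\{x\in X\mid\rank A_\mu(x)\le 2k\}
\]
are invariant closed subvarieties of $X$. By \eqref{rank}, $T_{2k}$
is the disjoint union of $D_{2k-2}$ and the set of tangential points
of rank $2k$.

The next lemma is Polishchuk's application of Bott's theorem
\cite{Polishchuk}; compare \cite{GP, Aza}. We include its short
proof.

\begin{lemm}\label{polish}
Suppose there is a tangential point of rank $2k\ge2$. Then $\dim
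D_{2k-2}\ge 2k-1$.
\end{lemm}

\begin{proof}
Let $U$ be a minimal non-empty invariant closed subvariety of
$T_{2k}-D_{2k-2}$. It is smooth and connected, and its closure $\bar
U$ in $X$ satisfies $\bar U-U\sub D_{2k-2}$. The image of $\sh|_U$
is a subbundle $\cF\sub T_U$ of rank $2k$. We write $\dim U=2k+q$,
so that the annihilator $N\dual\sub\Omega^1_U$ of $\cF$ has rank
$q$.

For $\xi\in\Omega^1_X|_U$, we set
\[
\nabla_{\sh\xi}\,\mu=\xi(Z_\mu)\,\mu .
\]
Because all points of $U$ are tangential, the right hand side
depends only on $\sh\xi$. By \eqref{change}, these local formulas
define a partial connection along $\cF$ on $K_X|_U$.

Suppose $D_{2k-2}$ is empty or has dimension at most $2k-2$. We
intersect $\bar U$ with $2k-1$ general very ample divisors, and let
$W$ be a component of the intersection. Then $W$ is contained in
$U$, and is a projective manifold of dimension $q+1$. As $K_X^{-1}$
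is ample, Lemma \ref{bott} says that $N\dual|_W\to\Omega^1_W$ is
generically surjective. This is impossible since $N\dual$ has rank
$q$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For $k\ge r$ we have $D_{2k}=X$, and the assertion is trivial. The
case $k=r-1$ follows from Lemma \ref{polish}, because the points of
rank $2r$ are tangential.

Now let $r\ge2$ and $k=r-2$. We consider $T_{2r-2}$, which contains
$D_{2r-4}$ and hence $D_0$. By the Kodaira vanishing theorem,
$H^i(X,\cO_X)=0$ for $i>0$. So $T_{2r-2}$ is non-empty by
Proposition \ref{zero}.

The form \eqref{border} is given by a skew-symmetric matrix of size
$n+1$. By \eqref{rank} its generic rank is $2r$, and $T_{2r-2}$ is
the locus where its rank drops. Theorem \ref{pfaff}, with
$c=n+1-2r$, gives
\[
\dim T_{2r-2}\ \ge\ n-(c+2)\ =\ 2r-3 .
\]
If $T_{2r-2}=D_{2r-4}$, this is the desired inequality. If not,
there is a tangential point of rank $2r-2\ge2$, and Lemma
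\ref{polish} gives $\dim D_{2r-4}\ge2r-3$. The proof of Theorem
\ref{main} is complete. \qed

\section{Remarks on the lower degeneracy loci}

We end by indicating what is missing for $k\le r-3$. By Proposition
\ref{zero}, the locus $D_{2k}$ is non-empty. By Lemma \ref{polish},
Conjecture \ref{bondal} can fail for $k$ only if no point of rank
$2k+2$ is tangential, that is, only if $T_{2k+2}=D_{2k}$. To repeat
the argument of section 4, one would apply Theorem \ref{pfaff} to
the restriction of $A_\mu$ to a component of $T_{2k+4}$, using the
corank of the form along that component. For $k=r-2$ this component
is $X$ itself. For smaller $k$ it is in general singular.

Theorem \ref{pfaff} is false on singular varieties. Let $B$ be the
variety of skew-symmetric $N\times N$ matrices of rank at most two,
with $N\ge4$. The tautological matrix has generic corank $c=N-2$,
and it drops rank only at the origin, which has codimension
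$2N-3=2c+1>c+2$. In this example $\Omega^1_B$ is not locally free,
so the proof of Lemma \ref{sym} breaks down.

Our bound on the dimension of $T_{2r-2}$ used the Jacobi identity
only to find the generic rank of $A_\mu$ and to show that the rank
drops somewhere. The example shows that a treatment of the lower
loci along these lines would have to use more of it.

\end{document}
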